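\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ent}{\mathsf{h}}
\newcommand{\ad}{\dim_{\mathrm{A}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{Bochner--Riesz means with restricted directions}
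\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bochner--Riesz means $B^\alpha_\Omega$ of a convex domain $\Omega\subset\R^2$ whose boundary uses a restricted set of directions. If this set has Assouad dimension $s$, we show that $B^\alpha_\Omega$ is bounded on $L^p$ for all $\alpha>0$ and $2\le p\le 3+1/s$. No arithmetic hypothesis is needed, and the exponent is sharp for every $s\in(0,1]$. This settles a problem raised by Orponen and Roy. If $\Omega$ is the convex hull of any Ahlfors $s$-regular subset of the parabola, we show that the critical exponent is exactly $2+2/s$.

A main step is to extend the C\'ordoba--Fefferman square function estimate from $L^4$ to $L^{2+2/s}$, for frequencies in an arbitrary set of Assouad dimension $s$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bochner--Riesz operator}
By a \emph{convex domain} we mean a bounded open convex set $\Omega\subset\R^2$ containing the origin. Let $\rho$ be its Minkowski functional. The \emph{Bochner--Riesz operator} of order $\alpha>0$ is given by
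\[
\widehat{B^\alpha_\Omega f}:=(1-\rho)_+^\alpha\,\widehat f,
\]
and its \emph{critical exponent} is
\[
p_\Omega:=\sup\{p: B^\alpha_\Omega\text{ is bounded on }L^p(\R^2)\text{ for all }\alpha>0\}.
\]
For the disc, $p_\Omega=4$ by the theorem of Carleson and Sj\"olin \cite{CS}. For a polygon, $p_\Omega=\infty$.

Let $N(\Omega,\delta)$ be the least number of supporting lines whose $\delta$-neighbourhoods cover $\partial\Omega$. The \emph{affine dimension} of $\Omega$ is $\kappa_\Omega:=\limsup_{\delta\to0}\log N(\Omega,\delta)/\log(1/\delta)$. The following result applies to every domain.

\begin{theorem}[Seeger--Ziesler \cite{SZ}]\label{t:SZ}
The operator $B^\alpha_\Omega$ is bounded on $L^p(\R^2)$ if $2\le p\le4$ and $\alpha>0$, or if $4\le p\le\infty$ and $\alpha>\kappa_\Omega(1-4/p)$.
\end{theorem}

These bounds cannot be improved in terms of $\kappa_\Omega$ alone. Cladek \cite{Cl} and Roy \cite{Roy} constructed domains with better bounds, and Cladek asked whether $p_\Omega>4$ can occur when $\kappa_\Omega>0$. Orponen and Roy \cite{ORoy} answered this with a domain satisfying $\kappa_\Omega=1/6$ and $p_\Omega\ge6$. All these domains are built from Cantor sets with very few additive relations.

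Let $\Theta(\Omega)\subset\mathbb S^1$ be the set of one-sided tangent directions of $\partial\Omega$. In their final remark, Orponen and Roy suggest that Theorem \ref{t:SZ} might be improved for \emph{every} $\Omega$ such that $\Theta(\Omega)$ is Ahlfors $s$-regular with $s<1$. Our main result proves this in sharp form. We write $\ad$ for Assouad dimension and $\ext\Omega$ for the set of extreme points of $\overline\Omega$.

\begin{theorem}\label{t:main}
Let $0<s\le\sigma\le1$, and let $\Omega$ be a convex domain with $\ad\Theta(\Omega)\le s$ and $\ad\ext\Omega\le\sigma$. Put
\[
p_0:=2+\frac1s+\frac1\sigma .
\]
Then $B^\alpha_\Omega$ is bounded on $L^p(\R^2)$ for
\begin{align*}
\alpha&>0 &&\text{when}\quad 2\le p\le p_0,\\
\alpha&>\kappa_\Omega(1-p_0/p)&&\text{when}\quad p_0\le p\le\infty.
\end{align*}
\end{theorem}

The choice $\sigma=1$ is always allowed, which gives the next statement.

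\begin{corollary}\label{c:main}
If $\ad\Theta(\Omega)\le s$, then $p_\Omega\ge3+1/s$. In particular, $p_\Omega>4$ whenever $\ad\Theta(\Omega)<1$.
\end{corollary}

For a compact set $E\subset\R$ with at least three points, let $\Omega(E)$ be the interior of the convex hull of $\{(\xi,\xi^2):\xi\in E\}$, translated so as to contain the origin. Theorem \ref{t:main} is sharp in both extreme cases $\sigma=s$ and $\sigma=1$.

\begin{theorem}\label{t:sharp}
Let $s\in(0,1)$.
\begin{enumerate}[label=(\alph*)]
\item If $E\subset\R$ is compact and Ahlfors $s$-regular, then $p_{\Omega(E)}=2+2/s$.
\item There is a convex domain $\Omega$ such that $\Theta(\Omega)$ is Ahlfors $s$-regular and $p_\Omega=3+1/s$. For this domain and any $p>p_\Omega$, the operator $B^\alpha_\Omega$ is unbounded on $L^p$ if $\alpha<\kappa_\Omega(1-p_\Omega/p)$.
\end{enumerate}
\end{theorem}

Thus the critical exponent of $\Omega(E)$ does not depend on the arithmetic of $E$. The middle-thirds Cantor set gives $p_\Omega=2+2\log3/\log2$. The self-similar domains with $\kappa_\Omega=1/6$ considered in \cite{ORoy} have $p_\Omega=8$. We do not prove sharpness for $s<\sigma<1$, and we say nothing about endpoint values of $\alpha$.

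\subsection{A square function estimate}
The exponent $4$ in Theorem \ref{t:SZ} comes from the biorthogonality argument of Fefferman \cite{Fe} and C\'ordoba \cite{Co}. The papers \cite{Cl,ORoy} reach higher even exponents by counting additive relations. We replace this counting by a metric hypothesis.

\begin{theorem}\label{t:square}
Let $E\subset[0,1)$ satisfy $\ad E\le s$, where $s\in(0,1]$, and let $\delta\in4^{-\N}$. For each dyadic interval $I$ of length $\delta^{1/2}$ meeting $E$, let $f_I$ be a Schwartz function with Fourier support in $\{\xi\in I,\ |\eta-\xi^2|\le\delta\}$. Then
\begin{equation}\label{e:square}
\Big\|\sum_If_I\Big\|_p\lesssim_{E,\epsilon}\delta^{-\epsilon}\Big\|\Big(\sum_I|f_I|^2\Big)^{1/2}\Big\|_p,\qquad 2\le p\le2+\frac2s,\quad\epsilon>0.
\end{equation}
For every $p>2+2/s$, the inequality fails for some $E$ with $\ad E\le s$.
\end{theorem}

Decoupling inequalities for such frequency sets were studied in \cite{CDGJLM} and \cite{DF}. Their right-hand side is $(\sum_I\|f_I\|_p^2)^{1/2}$, which is too large to yield Bochner--Riesz bounds of every positive order.

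\subsection{An incidence theorem}
To pass from the parabola to general convex curves, we need to control the set where a sum of tubes is much larger than its local average.

\begin{definition}[Thin sets]
A set $E\subset\R$ is \emph{$s$-thin} if there is a function $\omega(K)=o(K)$ such that, for all $K\in\N$, $r>0$ and intervals $I$ of length $2^Kr$, the set $E\cap I$ can be covered by $2^{sK+\omega(K)}$ intervals of length $r$.
\end{definition}

This is equivalent to $\ad E\le s$. For finite sets the content lies in $\omega$, on which all constants may depend. Affine images and subsets of $E$ are $s$-thin with the same $\omega$.

Fix $A\ge2$, and write $v_l(x)=v_l^A(x):=l^{-1}(1+|x|/l)^{-A}$.

\begin{theorem}\label{t:incidence}
Let $s\in(0,1]$ and $q:=1+1/s$. Let $\Theta\subset[0,1)$ be finite and $s$-thin, and let $h_\theta\in L^q(\R)$, $\theta\in\Theta$, be non-negative. For $a\in\N$, put
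\[
G_a(x,t):=\sum_{\theta\in\Theta}(h_\theta*v_{2^{-a}})(x-\theta t),\qquad
\Sigma_a:=\sum_{|\nu|=2^{-a}}\Big\|\sum_{\theta\in\Theta\cap\nu}h_\theta*v_{2^{-a}}\Big\|_q^q,
\]
where $\nu$ runs over dyadic intervals. Then, for $0\le a\le n$ and $\epsilon>0$,
\[
\big\|(G_n-C_\epsilon2^{\epsilon(n-a)}G_a)_+\big\|_{L^q(\R\times[0,1))}^q\lesssim_\epsilon2^{\epsilon n}\max_{a\le k\le n}\Sigma_k .
\]
\end{theorem}

The incidence theorem of \cite{ORoy} has the same exponent $q$. It assumes $s\ge1/2$ and a Katz--Tao condition on the tubes, but it tolerates quasi-Assouad dimension in place of Assouad dimension. The case $a=0$ above yields the $L^{1+s}$ Nikod\'ym maximal bound asked for in \cite{ORoy}. We record it as Corollary \ref{c:nik}, since we need it along the way.

\subsection{Paper outline}
Everything rests on Proposition \ref{p:entropy}, proved in Section \ref{s:entropy}. It concerns a random point and a random line through it. Suppose the position along the line is uncertain at scale $2^{-b}$, and the slope is uncertain at scale $2^{-c}$. Then the transversal position is equidistributed just above the scale $2^{-b-c}$, unless $(b,c)$ lies in a small exceptional set.

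Orponen and Shmerkin \cite{OS}, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, proved optimal projection and Furstenberg estimates for directions that are spread out at most scales. Their theorems express the same phenomenon, and are the closest earlier work on the geometric side. They are derived from a sum-product estimate, and we do not use them. Examples in \cite{ORen} show that the uniformity in the scales matters for results of this kind. Our proof uses the Kac--Bernstein principle that independence in two coordinate systems forces invariance. The independence comes from telescoping mutual information, as in the entropy decrement argument \cite{Ta}. The cells we use are the phase space boxes of \cite{CPZ}.

Section \ref{s:incidence} proves Theorem \ref{t:incidence}. Section \ref{s:square} proves Theorem \ref{t:square} by a broad--narrow argument \cite{BG}, in which ``broad'' means branching at many scales. The broad estimate is proved scale by scale, in the spirit of \cite{Gu,HS}. Section \ref{s:convex} treats general convex curves with the high--low method and the pruning of Guth, Maldague and Wang \cite{GMW}. Section \ref{s:BR} deduces Theorems \ref{t:main} and \ref{t:sharp}, following the scheme of \cite{Co,SZ}.

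\subsection{Notation}
Logarithms are in base $2$, $0\in\N$, and $e(u):=e^{2\pi iu}$. Implicit constants may depend on exponents, on $\omega$, and on constants in Fourier support conditions. Dependence on the large parameter $K$ is displayed until $K$ has been fixed in terms of $\epsilon$. We write $H$ for Shannon entropy and $\ent$ for differential entropy. \emph{Gibbs' inequality} is $\ent(X)+\E\log F(X)\le\log\int F$, and likewise for sums.

Points of $\R^2$ are $z=(x,t)$, and frequencies are $(\xi,\eta)$. Put
\[
P=P(\theta,l,L):=\{|x-\theta t|\le l,\ |t|\le L\},\qquad P^*:=\{|\xi|\le1/l,\ |\eta+\theta\xi|\le1/L\}.
\]
Let $\|\cdot\|_P$ be the norm with unit ball $P$, and let $w_P^A:=|P|^{-1}(1+\|\cdot\|_P)^{-A}$ for $A>2$. We write $w^A$ when $P=P(0,1,1)$. Convolution with $v_l$ acts on the variable $x$ only. We use three standard facts.
\begin{enumerate}[label=(W\arabic*)]
\item If $F\ge0$, the values of $F*w_P^A$ at $z$ and $z'$ differ by at most a factor $(1+\|z-z'\|_P)^A$. Hence, for $A'\ge A+3$, we have $w_P^A*w_{P'}^{A'}\lesssim w_P^A$ if $P'\subset CP$, and $w_P^A*v_l^{A'}\lesssim w_P^A$ for $P=P(\theta,l,L)$. Also $w_P^A*w_{rP}^A\lesssim w_P^A$ for $r\le1$.
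\item If $\widehat u$ is supported in a translate of $CP^*$, then $|u|^2\lesssim|u|^2*w_P^A$.
\item If the $(1/l)$-neighbourhoods of the $\xi$-projections of the supports of $\widehat{u_i}$ have bounded overlap, then $|\sum u_i|^2*v_l\lesssim\sum|u_i|^2*v_l$.
\end{enumerate}

\section{The entropy lemma}\label{s:entropy}

Let $(x,t,\theta)$ be a random vector in $\R\times[0,1)\times[0,1)$. For $b,c\in\N$, put
\[
t_b:=2^{-b}\lfloor2^bt\rfloor,\quad\theta_c:=2^{-c}\lfloor2^c\theta\rfloor,\quad y_{b,c}:=\lfloor2^{b+c}(x-\theta_ct)\rfloor,\quad Q_{b,c}:=(t_b,\theta_c,y_{b,c}).
\]
A value of $Q_{b,c}$ confines $X:=(x,t)$ to a parallelogram of width $2^{-b-c}$, height $2^{-b}$ and slope $\theta_c$. We call this a \emph{cell}. Fix an integer $K\ge1$.

\begin{definition}
A random variable $\Phi\ge0$ is a \emph{$(b,c)$-density with constant $C$} if the following holds for each value of $(t_b,\theta_c)$. There is a function $\varphi\colon\Z\to[0,\infty)$, with average at most $C$ over any $2^K$ consecutive integers, such that $\Phi\le\varphi(y_{b,c})$.

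We say that $\theta$ \emph{branches at $c$} if, given any value of $\theta_c$, two independent copies of $\theta_{c+K}$ differ by at least $2^{1-c-K}$ with probability at least $1/2$.
\end{definition}

\begin{remark}\label{r:density}
Let $F,F'$ be positive functions on $\R^2$ determined by $\theta_c$. Suppose that $F$ varies by a bounded factor on each cell, that $F'$ varies by a bounded factor on any $2^K$ horizontally consecutive cells, and that $F*v_{2^{K-b-c}}\lesssim F'$. Then $F(X)/F'(X)$ is a $(b,c)$-density with bounded constant. Indeed, take $\varphi$ to be the supremum of $F/F'$ over a cell, and average $F$ along the bottom edges of the $2^K$ cells.
\end{remark}

\begin{prop}\label{p:entropy}
For every $K$ there is an integer $N_K$ with the following property. For any random vector as above, there is a set $\mathcal E\subset\N^2$ satisfying
\begin{equation}\label{e:exc}
|\mathcal E\cap(\mathcal B\times\mathcal C)|\le N_K(|\mathcal B|+|\mathcal C|),\qquad\mathcal B,\mathcal C\subset\N,
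\end{equation}
such that the following holds for $(b,c)\notin\mathcal E$. Let $\Phi$ be a $(b,c)$-density with constant at most $K$, and let $S:=\{\Phi\ge K^2\}$.
\begin{enumerate}[label=(\alph*)]
\item If $\theta$ takes values in an $s$-thin set and $\Prob(S)=1$, then
\[
H(t_{b+K}\mid Q_{b,c})+s^{-1}H(\theta_{c+K}\mid Q_{b,c})\le K+o(K).
\]
\item If $\theta$ is independent of $X$ and branches at $c$, then
\[
H(t_{b+K}\mid Q_{b,c})\le K(1-\Prob(S))+O(1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $L:=4K$, and let $\zeta$ be uniform on $[0,2^L)$ and independent of $(x,t,\theta)$. Given $(b,c)$, define
\[
T:=2^b(t-t_b),\qquad V:=2^c(\theta-\theta_c),\qquad Y:=2^{b+c}(x+\zeta-\theta_c(t-t_b)),\qquad Y':=Y-TV,
\]
and let $k:=2^{b+c}\theta_ct_b\in\Z$. Then
\[
Y-k=2^{b+c}(x+\zeta-\theta_ct)\quad\text{and}\quad Y'=2^{b+c}(x+\zeta-\theta(t-t_b)).
\]
Consider the variables
\[
U_{b,c}:=(\zeta,t_b,\theta_c,\lfloor2^{-L}(Y-k)\rfloor),\qquad U'_{b,c}:=(\zeta,t_b,\theta_c,\lfloor2^{-L}Y'\rfloor).
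\]
By the formulas above, $U_{b+1,c}$ determines $U_{b,c}$, and $U'_{b,c+1}$ determines $U'_{b,c}$. So the quantities
\begin{align*}
i(b,c)&:=H(\theta_{c+L}\mid U_{b,c})-H(\theta_{c+L}\mid U_{b+2L,c}),\\
i'(b,c)&:=H(t_{b+L}\mid U'_{b,c})-H(t_{b+L}\mid U'_{b,c+2L})
\end{align*}
are non-negative. Each entropy here is at most $L$, so telescoping gives $\sum_bi(b,c)\le2L^2$ and $\sum_ci'(b,c)\le2L^2$. Let $\mathcal E:=\{\max(i,i')>4^{-L}\}$. Then \eqref{e:exc} holds with $N_K:=2L^24^L$.

Fix $(b,c)\notin\mathcal E$. A bar will denote rounding down to $2^{-L}\Z$. Let
\[
D:=(\zeta,t_b,\theta_c,\lfloor2^{-L}Y\rfloor,\lfloor2^{-L}(Y-k)\rfloor).
\]
Conditionally on $D$, let $\pi$ and $\pi'$ be the laws of $\bar T$ and $\bar V$. Let $\mu_u$ be the law of $Y$ given $D$ and $\bar T=u$, and let $\mu'_{u'}$ be the law of $Y'$ given $D$ and $\bar V=u'$. Write $\mu+h$ for the translate of a measure. Let $\|\mu\|_*$ be the supremum of $|\int\phi\,d\mu|$ over $1$-Lipschitz functions with $|\phi|\le1$. This norm is translation invariant.

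\begin{claim}\label{cl:indep}
We have $\E\sum_{u,u'}\pi(u)\pi'(u')\|\mu_u-(\mu'_{u'}+uu')\|_*\lesssim2^{-L}$.
\end{claim}

\begin{proof}
Define $D'$ like $D$, with $Y'$ in place of $Y$. Since $Y$ is uniform modulo $2^L$ given $(x,t,\theta)$, and $|Y-Y'|\le1$, we have $\Prob(D\ne D')\lesssim2^{-L}$.

Now $D$ determines $U_{b,c}$, and $U_{b+2L,c}$ determines $(D,\bar T,\bar Y)$. Hence the mutual information of $\bar V$ and $(\bar T,\bar Y)$ given $D$ is at most $i(b,c)\le4^{-L}$. Similarly, the mutual information of $\bar T$ and $(\bar V,\bar Y')$ given $D'$ is at most $4^{-L}$. By Pinsker's inequality, in each case the joint law is within $O(2^{-L})$ of its conditionally independent version in total variation. Passing to the conditionally independent version is a Lipschitz operation in total variation. So we may replace $D'$ by $D$ in the second statement.

Given $D$, consider the distribution of $Y$ restricted to the event $\{\bar T=u,\bar V=u'\}$. By the first statement it is close to $\pi(u)\pi'(u')\mu_u$. By the second statement and $Y=Y'+\bar T\bar V+O(2^{-L})$, it is close to $\pi(u)\pi'(u')(\mu'_{u'}+uu')$. In both cases the errors, measured in $\|\cdot\|_*$, summed over $u,u'$ and averaged over $D$, are $O(2^{-L})$.
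\end{proof}

Given $D$, draw $u_1,u_2$ from $\pi$ and $u_1',u_2'$ from $\pi'$ independently. Put $h:=(u_1-u_2)(u_1'-u_2')$. Applying Claim \ref{cl:indep} to the four pairs $(u_i,u_j')$ and using the triangle inequality, we obtain
\begin{equation}\label{e:inv}
\E\|\mu_{u_1}-(\mu_{u_1}+h)\|_*\lesssim2^{-L}.
\end{equation}

On $S$, the integer $y_{b,c}$ lies in $\{\varphi\ge K^2\}$. This set contains at most $2^K/K$ of any $2^K$ consecutive integers. Thus, on $S$, the variable $Y$ lies in a set $Z$ determined by $D$, which is a union of unit intervals of which $O(2^K/K)$ meet any interval of length $2^K$. Let $\phi:=(1-\dist(\cdot,Z))_+$.

Suppose that $|u_1-u_2|\ge2^{-K}$ and $|u_1'-u_2'|\ge2^{-K}$. Then $2^{-2K}\le|h|\le1$, so $n_h:=\lceil2^K/|h|\rceil\le2^{3K}$, and
\[
\int\phi\,d\mu_{u_1}\le\sup_y\frac1{n_h}\sum_{0\le j<n_h}\phi(y+jh)+n_h\|\mu_{u_1}-(\mu_{u_1}+h)\|_* .
\]
The supremum is $O(1/K)$. Define the random variables
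\[
\mathsf p:=\pi\{u:|u-\bar T|\ge2^{-K}\},\qquad\mathsf p':=(\pi'\times\pi')\{|u_1'-u_2'|\ge2^{-K}\}.
\]
The last inequality and \eqref{e:inv} give
\begin{equation}\label{e:excl}
\E[\mathsf p\,\mathsf p'\mathbf 1_S]\le\E[\mathsf p\,\mathsf p'\phi(Y)]\lesssim1/K+2^{3K-L}\lesssim1/K.
\end{equation}

It remains to bound the entropies. Since $(Q_{b,c},\zeta)$ determines $D$ up to $O(1)$ choices, $H(t_{b+K}\mid Q_{b,c})\le H(t_{b+K}\mid D)+O(1)$. Condition further on $u_2$, which is independent of $t$ given $D$, and reveal whether $|u_2-\bar T|<2^{-K}$. If so, $t_{b+K}$ has at most three possible values, and otherwise at most $2^K$. Therefore
\[
H(t_{b+K}\mid Q_{b,c})\le K\,\E\mathsf p+O(1).
\]
In case (a), the same argument gives $H(\theta_{c+K}\mid Q_{b,c})\le sK\,\E\mathsf p'+o(K)$. Now (a) follows from \eqref{e:excl} and $\mathsf p+\mathsf p'\le1+\mathsf p\mathsf p'$.

In case (b), the law of $\theta$ given $D$ is its law given $\theta_c$, so $\mathsf p'\ge1/2$. Then \eqref{e:excl} gives $\E\mathsf p\le1-\Prob(S)+O(1/K)$.
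\end{proof}

\section{The incidence theorem}\label{s:incidence}

We use the notation of Theorem \ref{t:incidence}. For a dyadic interval $\nu$, define $G_{\nu,a}$ like $G_a$, but summing only over $\theta\in\Theta\cap\nu$. We first treat two scales with bounded ratio.

\begin{lemma}\label{l:window}
For every $\epsilon\in(0,1)$ there is an integer $M\ge1$ such that, for all $n\ge M$,
\[
\int_{\mathcal H_n}G_n^q\lesssim_\epsilon2^{\epsilon n}\Sigma_n,\qquad\mathcal H_n:=\{z\in\R\times[0,1):G_n(z)>2^{\epsilon M}G_{n-M}(z)\}.
\]
\end{lemma}

\begin{proof}
Take $K$ large in terms of $\epsilon$, and put $m:=\lceil8KN_K/\epsilon\rceil$ and $M:=mK$. We may assume that no $h_\theta$ vanishes identically. We may also replace $\mathcal H_n$ by a bounded subset of positive measure. Let $\mathcal Z$ be the resulting integral.

Let $X=(x,t)$ have density $G_n^q/\mathcal Z$ on $\mathcal H_n$. Given $X$, choose a dyadic interval $\nu$ of length $2^{-n}$ with probability $G_{\nu,n}(X)/G_n(X)$, and put $\theta:=\min(\Theta\cap\nu)$. Let $\nu_c\supset\nu$ be the dyadic interval of length $2^{-c}$. Write
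\[
\mathcal C:=K\N\cap[0,n-M],\qquad\mathcal A:=\{n,n-K,\dots,n-M+K\}.
\]
Split $\mathcal C$ into $n_0$ blocks of consecutive elements, with sizes differing by at most one.

\begin{claim}\label{cl:stable}
For a suitable $n_0=O_\epsilon(1)$, there is an event $\mathcal G$ of probability $\gtrsim_\epsilon1$ with the following property. For all but $n_0/K$ blocks $\mathcal C'$, there is a non-random set $\mathcal A'\subset\mathcal A$ with $|\mathcal A'|\ge\epsilon m/4$ such that, on $\mathcal G$,
\begin{equation}\label{e:conc}
G_{\nu_c,a}(X)\ge K^2G_{\nu_c,a-K}(X),\qquad a\in\mathcal A',\ c\in\mathcal C'.
\end{equation}
\end{claim}

\begin{proof}
Let $a\in\mathcal A\cup\{n-M\}$. Given $X$, the sequence $R_a(c):=G_{\nu_c,a}(X)/G_{\nu_c,n}(X)$, $0\le c\le n$, is a martingale. Its values are bounded above and below by positive constants depending on $M$, because $v_{2^{-a}}\sim_Mv_{2^{-n}}$.

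Call a block \emph{stable} if every $R_a$ varies on it by at most a factor $2$. By Doob's $L^2$ inequality and the orthogonality of martingale increments, the expected number of unstable blocks is $O_M(1)$. So, for $n_0$ large, at most $n_0/K$ blocks are unstable with probability at least $3/4$. Also $R_{n-M}(0)\le2^{-\epsilon M}$. So, with probability at least $3/4$, we have $R_{n-M}(c)\le2^{2-\epsilon M}$ for all $c$.

Suppose that both events occur, and let $c$ be the first element of a stable block. The $m$ numbers $\log(R_a(c)/R_{a-K}(c))$, $a\in\mathcal A$, are at most $K$ and have sum at least $\epsilon M-2$. Hence at least $\epsilon m/4$ of them exceed $\epsilon K/2$. For these $a$, stability gives \eqref{e:conc} on the whole block, since $2^{\epsilon K/2-2}\ge K^2$. There are $O_\epsilon(1)$ possibilities for the list of stable blocks and their sets $\mathcal A'$. Let $\mathcal G$ correspond to the most likely one.
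\end{proof}

From now on, entropies and expectations refer to the law conditioned on $\mathcal G$. Let $W:=(x-\theta t,\theta)$ be the random line.

\begin{claim}\label{cl:sum}
We have $H(t_n\mid W)+s^{-1}H(\theta\mid X)\le(1+\epsilon)n+O_\epsilon(1)$.
\end{claim}

\begin{proof}
Put $\beta_b:=H(t_{b+K}\mid t_b,W)$ and $\beta_c':=H(\theta_{c+K}\mid\theta_c,X)$. Both lie in $[0,K]$. Since $\theta_n$ determines $\theta$, the chain rule bounds the left-hand side of the claim by
\begin{equation}\label{e:chain}
\sum_{c\in\mathcal C}(\beta_{n-c}+\beta_c'/s)+O(M).
\end{equation}
The pair $(\theta_c,X)$ determines $Q_{b,c}$, and $(t_b,W)$ determines it up to two choices. Thus $\beta_b\le H(t_{b+K}\mid Q_{b,c})+1$ and $\beta'_c\le H(\theta_{c+K}\mid Q_{b,c})$.

Let $\mathcal C'$ and $\mathcal A'$ be as in Claim \ref{cl:stable}. By Remark \ref{r:density}, the ratio $G_{\nu_c,a}(X)/G_{\nu_c,a-K}(X)$ is an $(a-c,c)$-density with bounded constant. So \eqref{e:conc} and Proposition \ref{p:entropy}(a) give
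\[
\beta_{a-c}+\beta_c'/s\le K+o(K),\qquad a\in\mathcal A',\ c\in\mathcal C',\ (a-c,c)\notin\mathcal E.
\]
The differences $a-c$ take at most $|\mathcal C'|+m$ values. By \eqref{e:exc} and the choice of $m$, there is $a\in\mathcal A'$ such that $(a-c,c)\in\mathcal E$ for at most $|\mathcal C'|/K+O_\epsilon(1)$ values $c\in\mathcal C'$. Replacing $a$ by $n$ changes $\sum_{c\in\mathcal C'}\beta_{a-c}$ by $O(M)$. Hence $\mathcal C'$ contributes at most $|\mathcal C'|(K+o(K))+O_\epsilon(1)$ to \eqref{e:chain}. The remaining blocks contribute $O(|\mathcal C|)+O_\epsilon(1)$ in total. Since $|\mathcal C|\le n/K+1$, the claim follows for $K$ large.
\end{proof}

The density of $(X,\theta)$ is $G_n^{q-1}G_{\nu,n}\mathbf 1_{\mathcal G}/(\mathcal Z\,\Prob(\mathcal G))$. Therefore
\[
\log\mathcal Z=\ent(X,\theta)+q\,\E\log G_{\nu,n}(X)+s^{-1}\E\log\frac{G_n(X)}{G_{\nu,n}(X)}+O_\epsilon(1).
\]
By the chain rule for relative entropy, the last expectation is at most $H(\theta\mid X)+\log(1/\Prob(\mathcal G))$. Next,
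\[
\ent(X,\theta)=\ent(W)+\ent(t\mid W)\le\ent(W)+H(t_n\mid W)-n.
\]
Finally, $G_{\nu,n}(X)\sim\sum_{\theta'\in\Theta\cap\nu}(h_{\theta'}*v_{2^{-n}})(x-\theta t)$, which is a function of $W$. So Gibbs' inequality gives $\ent(W)+q\,\E\log G_{\nu,n}(X)\le\log\Sigma_n+O(1)$. Together with Claim \ref{cl:sum}, this yields $\log\mathcal Z\le\log\Sigma_n+\epsilon n+O_\epsilon(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:incidence}]
Use $G_k\le2^{\epsilon M}G_{k-M}+G_k\mathbf 1_{\mathcal H_k}$ for $k=n,n-M,\dots$, as long as $k-M\ge a$. Since $G_k\sim_MG_a$ when $|k-a|\le M$, we get
\[
G_n\le C_\epsilon2^{\epsilon(n-a)}G_a+2^{\epsilon n}\sum_{a+M\le k\le n}G_k\mathbf 1_{\mathcal H_k}.
\]
Now apply Lemma \ref{l:window} and rename $\epsilon$.
\end{proof}

We will use the theorem through two corollaries.

\begin{corollary}\label{c:nik}
Let $\Theta\subset[0,1)$ be $s$-thin, $l>0$ and $R\ge1$. The operator $\mathcal MF:=\sup_{\theta\in\Theta}|F|*w^{5/2}_{P(\theta,l,lR)}$ has norm $O_\epsilon(R^\epsilon)$ on $L^{1+s}(\R^2)$.
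\end{corollary}

\begin{proof}
We have $w_P^{5/2}\lesssim\sum_{k\ge0}2^{-k/2}|2^kP|^{-1}\mathbf 1_{2^kP}$. By dilation invariance, it suffices to treat averages over $P_\theta:=P(\theta,2^{-n},1)$, where $2^n\sim R$. We may take $\Theta$ finite. After linearising the supremum and dualising, we must show that
\[
\Big\|\sum_\theta F_\theta*\frac{\mathbf 1_{P_\theta}}{|P_\theta|}\Big\|_q\lesssim_\epsilon2^{\epsilon n}\Big\|\sum_\theta F_\theta\Big\|_q,\qquad F_\theta\ge0.
\]
On the strip $\R\times[0,1)$, the function on the left is $\lesssim G_n$, where $h_\theta(y):=\int_{-1}^2F_\theta(y+\theta t,t)\,dt$. Inside $h_\theta*v_{2^{-k}}$, moving $\theta$ by $2^{-k}$ in this integral costs a bounded factor. So Minkowski's inequality gives
\[
\Sigma_k\lesssim\sum_{|\nu|=2^{-k}}\Big\|\sum_{\theta\in\nu}F_\theta\Big\|^q_{L^q(\R\times[-1,2])}\le\Big\|\sum_\theta F_\theta\Big\|^q_{L^q(\R\times[-1,2])}.
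\]
Also $\|G_0\|_{L^q(\R\times[0,1))}^q\lesssim\Sigma_0$. Apply Theorem \ref{t:incidence} with $a=0$, and sum over translates of the strip.
\end{proof}

\begin{corollary}\label{c:high}
Let $l>0$, $R\ge1$ and $\Lambda\in2^\N$. Let $\{\theta_i\}\subset[0,1)$ be finite and $s$-thin, and let $\Delta_i\in[1/R,2]$ be such that the intervals $[\theta_i,\theta_i+\Delta_i)$ are disjoint. Put $g_i:=F_i*w^A_{P(\theta_i,l,l/\Delta_i)}$ with $F_i\ge0$, and $g:=\sum g_i$. If $v$ has exponent at least $A+3$, then
\[
\|(g-C_\epsilon\Lambda^\epsilon g*v_{\Lambda l})_+\|_q^q\lesssim_\epsilon R^\epsilon\Lambda^q\sum_i\|g_i\|_q^q.
\]
\end{corollary}

\begin{proof}
The function inside the norm is subadditive in $g$. So, at a logarithmic cost, we may assume that $\Delta_i\sim2^{-n}$ for all $i$. If $2^n\le\Lambda$, there are $O(\Lambda)$ indices, and H\"older's inequality suffices.

Otherwise, rescale so that $l=2^{-n}$, and put $h_{\theta_i}:=g_i(\cdot,0)$ and $a:=n-\log\Lambda$. By (W1), on $\R\times[0,1)$ we have $g\sim G_n$ and $g*v_{\Lambda l}\sim G_a$. An interval of length $2^{-a}$ contains $O(\Lambda)$ slopes. Hence $\Sigma_k\lesssim\Lambda^q\sum_i\|g_i\|^q_{L^q(\R\times[0,1))}$ for $k\ge a$. Apply Theorem \ref{t:incidence} and sum over strips.
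\end{proof}

\section{Square function estimate}\label{s:square}

We work with general convex curves, normalised so that the caps have unit length.

\begin{definition}[Admissible families]
Let $1\le R\le N$ and $\J\subset\Z\cap[0,N)$. Let $\gamma$ be convex, and let $\theta_j\in[0,1)$ be a subgradient of $\gamma$ at $j\in\J$. Assume that $\theta_{j'}-\theta_j\ge1/R$ for $j<j'$. Put $P_j:=P(\theta_j,1,R)$. A family $\{f_j\}_{j\in\J}\subset L^2(\R^2)$ is \emph{admissible} if each $\widehat{f_j}$ is supported in $(j,-\gamma(j))+C_0P_j^*$, where $C_0$ is a fixed constant.
\end{definition}

Write $f:=\sum_jf_j$, and $f_\tau:=\sum_{\theta_j\in\tau}f_j$ for dyadic intervals $\tau\subset[0,1)$. Let $|\tau|\ge1/R$ and $\theta_\tau:=\min\tau$. The functions
\begin{equation}\label{e:rescale}
f_j(x+\theta_\tau t/|\tau|,\,t/|\tau|),\qquad\theta_j\in\tau,
\end{equation}
form an admissible family with slopes $(\theta_j-\theta_\tau)/|\tau|$ and parameter $R|\tau|$. This change of variables matches the old and new parallelograms $P_j$. It preserves the thinness of the indices and of the slopes.

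\subsection{Reduction to branching families}
Let $K$ be large, and put $m:=KN_K$ and $d:=Km$. A family $\T$ of dyadic subintervals of $[0,1)$ of length $2^{-dK}$ is \emph{branching} if the left endpoint of a uniformly random member branches at $m$ different values $c\in K\N\cap[0,dK)$. Define
\[
\mathrm{Br}:=\max_{\T\text{ branching}}\ \min_{\tau\in\T}|f_\tau|.
\]
Define $\mathrm{Br}_\tau$ in the same way, with each $\T$ mapped affinely from $[0,1)$ into $\tau$. Under \eqref{e:rescale}, it becomes the function $\mathrm{Br}$ of the rescaled family.

\begin{lemma}\label{l:bn}
For every admissible family and $p\ge1$,
\[
\|f\|_p^p\lesssim_KR^{5p/K}\Big(\sum_j\|f_j\|_p^p+\max_{1\le2^i\le R}\sum_{|\tau|=2^{-i}}\|\mathrm{Br}_\tau\|_p^p\Big).
\]
\end{lemma}

\begin{proof}
We first show that any family $\mathcal S$ of more than $8^d$ dyadic intervals of length $2^{-dK}$ contains a branching family. View $\mathcal S$ as a set of leaves in the $2^K$-ary tree of depth $d$, and process the levels from the bottom up. At each level, keep either the nodes with at least three surviving children or those with at most two, whichever retains more leaves. More than $4^d=2^d2^{Km}$ leaves survive. So the first alternative occurred on at least $m$ levels. On $m$ of these levels, select two non-adjacent children of each node. On all other levels, select one child. The selected leaves form a branching family.

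Given $z$, apply this to $\mathcal S:=\{\tau:|f_\tau(z)|\ge2^{-dK-1}|f(z)|\}$. Since $|f(z)|\le2\sum_{\tau\in\mathcal S}|f_\tau(z)|$, we get
\[
|f|\le2^{3d+1}\max_{|\tau|=2^{-dK}}|f_\tau|+2^{dK+1}\mathrm{Br}.
\]
Iterate this until $|\tau|<1/R$, when $f_\tau$ has at most one term. The accumulated factor is $O_K(R^{4/K})$, and there are $O(1+\log R)$ steps.
\end{proof}

\subsection{The broad estimate}

\begin{prop}\label{p:broad}
Let $\sigma\in(0,1]$, $q:=1+1/\sigma$, $C_1\ge1$, $A\ge3$ and $\epsilon>0$. The following holds for all sufficiently large $K$. Let $\T$ be branching, and let $\J\subset\Z\cap[0,2^n)$ be $\sigma$-thin. For each $\tau\in\T$, let $\gamma_\tau$ be a Lipschitz function with $\gamma_\tau'\in\overline\tau$ almost everywhere. Let $u_\tau=\sum_{j\in\J}u_{\tau,j}$, where $u_{\tau,j}\in L^2$ has Fourier support within distance $C_1$ of $(j,-\gamma_\tau(j))$. Then, for every unit square $Q$ and $z_0\in Q$,
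\[
\int_Q\min_{\tau\in\T}|u_\tau|^{2q}\lesssim_K2^{\epsilon n}\Big(\sum_{\tau,j}|u_{\tau,j}|^2*w^A(z_0)\Big)^q.
\]
\end{prop}

\begin{proof}
We may assume that $Q=[0,1)^2$, that $n>2dK$, and that the integral $\mathcal Z$ is positive. Let $X$ have density $\min_\tau|u_\tau|^{2q}/\mathcal Z$ on $Q$. Independently, let $\theta$ be the left endpoint of a uniformly random member of $\T$.

Put $\mathcal B:=K\N\cap[K,n-dK]$ and $b_1:=\max\mathcal B$. By \eqref{e:exc}, among the $m$ branching values there is one, say $c$, for which
\begin{equation}\label{e:few}
|\{b\in\mathcal B:(b,c)\in\mathcal E\}|\le|\mathcal B|/K+N_K.
\end{equation}
For a dyadic interval $J$, write $u_{\tau,J}:=\sum_{j\in J}u_{\tau,j}$. For $c\le a\le n$, put $P_a:=P(\theta_c,2^{-a},2^{c-a})$ and
\[
F_a:=\sum_{\tau\subset[\theta_c,\theta_c+2^{-c})}\ \sum_{|J|=2^a}|u_{\tau,J}|^2*w^A_{P_a}.
\]
Each $u_{\tau,J}$ in this sum has Fourier support in a translate of $O(C_1)P_a^*$. Let $v$ have exponent $A+3$. We claim that
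\begin{equation}\label{e:two}
F_{a+K}\le2^{\sigma K+o(K)}F_a\quad\text{and}\quad F_{a+K}*v_{2^{-a}}\lesssim F_a.
\end{equation}
Indeed, if $|J|=2^{a+K}$, then $u_{\tau,J}$ is a sum of at most $2^{\sigma K+o(K)}$ functions $u_{\tau,J'}$ with $|J'|=2^a$. Separate these by Cauchy--Schwarz for the first bound, and by (W3) for the second. Then use $|u_{\tau,J'}|^2\lesssim|u_{\tau,J'}|^2*w^A_{P_a}$, and absorb the remaining convolutions by (W1).

For $b\in\mathcal B$, put
\[
\Phi_b:=F_{b+c}(X)/F_{b+c-K}(X),\qquad\lambda_b:=\E\log\Phi_b.
\]
By (W1), \eqref{e:two} and Remark \ref{r:density}, $\Phi_b$ is a $(b,c)$-density with bounded constant. The variable $Q_{b-K,c}$ confines $y_{b,c}$ to $2^K$ consecutive integers. So Gibbs' inequality gives
\begin{equation}\label{e:trans}
H(y_{b,c}\mid t_b,Q_{b-K,c})\le K-\lambda_b+O(1).
\end{equation}
The first bound in \eqref{e:two} gives $\lambda_b\le\sigma K\,\Prob(\Phi_b\ge K^2)+o(K)$. Hence Proposition \ref{p:entropy}(b) yields
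\begin{equation}\label{e:long}
H(t_{b+K}\mid Q_{b,c})\le K-\lambda_b/\sigma+o(K),\qquad(b,c)\notin\mathcal E.
\end{equation}
For $(b,c)\in\mathcal E$, the same bound holds with an additional term $K$ on the right.

Now add \eqref{e:trans} and \eqref{e:long} over $b\in\mathcal B$, using the chain rule and \eqref{e:few}. For $K$ large, we obtain
\[
H(Q_{b_1,c})\le2b_1-q\sum_{b\in\mathcal B}\lambda_b+\epsilon n+O_K(1).
\]
The sum telescopes to $\E\log(F_{b_1+c}(X)/F_c(X))$. The cells have area at most $2^{-2b_1}$, so $\ent(X)=\ent(X\mid\theta_c)\le H(Q_{b_1,c})-2b_1$. Thus
\[
\ent(X)+q\,\E\log F_{b_1+c}(X)\le q\,\E\log F_c(X)+\epsilon n+O_K(1).
\]
Since $n-b_1=O_K(1)$, Cauchy--Schwarz and (W2) give $\min_\tau|u_\tau|^2\lesssim_KF_{b_1+c}$. So the left-hand side is at least $\log\mathcal Z-O_K(1)$. Finally, $F_c(X)\lesssim_K\sum_{\tau,j}|u_{\tau,j}|^2*w^A(z_0)$.
\end{proof}

For an admissible family, convexity shows that the points $(j,\gamma(j))$ with $\theta_j\in\tau$ lie on a graph with slopes in $\overline\tau$. So Proposition \ref{p:broad} applies to $u_\tau=f_\tau$.

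\begin{proof}[Proof of \eqref{e:square}]
After a linear change of variables, the functions $f_I$ form an admissible family with $N=R=\delta^{-1/2}$ and $\gamma(\xi)=\xi^2/(2N)$. Its index set is $s$-thin, uniformly in $\delta$.

Let $2\le p\le2+2/s$. For any admissible family with $s$-thin index set, Proposition \ref{p:broad} and H\"older's inequality on unit squares give
\[
\|\mathrm{Br}\|_p^p\lesssim_KN^\epsilon\int\Big(\sum_j|f_j|^2*w^3\Big)^{p/2}\lesssim N^\epsilon\int\Big(\sum_j|f_j|^2\Big)^{p/2}.
\]
By \eqref{e:rescale}, the final bound also holds for $\mathrm{Br}_\tau$, with the sum restricted to $\theta_j\in\tau$. Since $u\mapsto u^{p/2}$ is superadditive, Lemma \ref{l:bn} with $K$ large completes the proof.
\end{proof}

\subsection{Sharpness of Theorem \ref{t:square}}
Let $p>2+2/s$, and fix an integer $\mu\ge p/2$. Let $B$ be a large power of $2$, and let $E$ be the set of numbers in $[0,1)$ whose base $B$ digits are less than $\lfloor B^s\rfloor$. Then $s':=\ad E\le s$, and $s'\to s$ as $B\to\infty$.

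Let $N:=B^k$, and let $\J$ be the set of integers in $[0,N)$ with the same digit restriction. Thus $|\J|=N^{s'}$. Choose a Schwartz function $\psi$ with $|\psi(x,0)|\ge1$ on $[0,1]$, and with Fourier support in a small neighbourhood of the origin inside $\{\xi\ge0\}$. In the coordinates of the last proof, take
\[
f_j(x,t):=e\big(jx-j^2t/(2N)\big)\,\psi(x-jt/N,\,t/N).
\]
The $\mu$-fold sumset of $\J$ has at most $\mu^k|\J|$ elements. So Cauchy--Schwarz gives $\int_0^1|\sum_je(jx)|^{2\mu}dx\ge\mu^{-k}|\J|^{2\mu-1}$. By Bernstein's inequality in $t$ and the bound $|\sum_je(jx)|\le|\J|$,
\[
\|f\|_p^p\gtrsim N^{-1}\int_0^1\Big|\sum_je(jx)\Big|^pdx\ge N^{-1}\mu^{-k}|\J|^{p-1}.
\]
On the other hand, $\sum_j|f_j|^2\lesssim_B|\J|(1+|t|)^{-s'}$, and $\int\sum_j|f_j|^2dx\lesssim|\J|$. For $B$ large we have $s'(p/2-1)>1$, so $\int(\sum_j|f_j|^2)^{p/2}\lesssim_B|\J|^{p/2}$. The ratio of the two sides is therefore $\gtrsim_BN^{s'(p/2-1)-1-\log\mu/\log B}$. This is a positive power of $N$ when $B$ is large. \qed

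\section{A variant for general convex curves}\label{s:convex}

Proposition \ref{p:broad} uses only the thinness of the positions. We now also exploit the thinness of the slopes.

\begin{theorem}\label{t:convex}
Let $0<s\le\sigma\le1$, and put $q_1:=1+1/\sigma$, $q_2:=1+1/s$ and $p:=q_1+q_2$. Let $\{f_j\}$ be admissible, with $\J$ $\sigma$-thin and $\{\theta_j\}$ $s$-thin. Then
\[
\|f\|_p^p\lesssim_\epsilon N^\epsilon\int(g+g^{q_2}),\qquad g:=\sum_j|f_j|^2*w^3_{P_j}.
\]
\end{theorem}

\begin{proof}
Since $1\le p/2\le q_2$, we have $\sum_j\|f_j\|_p^p\lesssim\int g^{p/2}\le\int(g+g^{q_2})$. The function $u\mapsto u+u^{q_2}$ is superadditive. So, by Lemma \ref{l:bn} and \eqref{e:rescale}, it suffices to prove the estimate for $F:=\min_{\tau\in\T}|f_\tau|$ in place of $f$, with loss $N^{O(\epsilon)}$. Here $\T$ is a fixed branching family, and $K$ is large in terms of $\epsilon$.

For dyadic $\beta,r>0$, let
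\[
U:=\{\beta<F\le2\beta,\ r/2<g\le r\}.
\]
On each unit square meeting $U$, we have $g\sim r$ and $\sum_j|f_j|^2*w^6\lesssim r$, by (W1) and (W2). Proposition \ref{p:broad} then gives
\begin{equation}\label{e:first}
\beta^p|U|\lesssim N^\epsilon\beta^{p-2q_1}r^{q_1}|\{g\sim r\}|\lesssim N^\epsilon(r/\beta)^{q_1-q_2}\int_{\{g\sim r\}}g^{q_2}.
\end{equation}

\begin{claim}\label{cl:second}
We also have $\beta^p|U|\lesssim N^{O(\epsilon)}(r/\beta)^{p-2}\int g$.
\end{claim}

Let us first finish the proof using the claim. The set $\{F^2\le g\}$ contributes at most $\int g^{p/2}$. Since $F^2\lesssim Ng$, only pairs with $r\lesssim\beta^2\lesssim Nr$ remain. There are $O(\log2N)$ such pairs for each value of $r$, and also for each value of $r/\beta$. If $r/\beta\ge1$, use \eqref{e:first} and $q_1\le q_2$, and sum over $r$. If $r/\beta<1$, use Claim \ref{cl:second} and sum a geometric series.

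\smallskip
\emph{Proof of Claim \ref{cl:second}.}
Let $k_1:=\lceil1/\epsilon\rceil$. Enlarging $N$ by a factor $O_\epsilon(1)$, we may write $N=\Lambda^{k_1}$ with $\Lambda\in2^\N$. For $0\le k\le k_1$, put $l_k:=\Lambda^k/N$ and $A_k:=3+3(k_1-k)$. Let $v$ have exponent $A_0+3$.

Let $\I_k$ consist of the non-empty sets $\{j\in\J\cap J:\theta_j\in\tau\}$, where $\tau\in\T$ and $J$ is a dyadic interval of length $1/l_k$. For $I\in\I_k$, put
\[
\theta_I:=\min_{j\in I}\theta_j,\qquad\Delta_I:=R^{-1}+\diam\{\theta_j:j\in I\},\qquad P_I:=P(\theta_I,l_k,l_k/\Delta_I).
\]
The intervals $[\theta_I,\theta_I+\Delta_I)$, $I\in\I_k$, are disjoint. We write $I'\prec I$ if $I\in\I_{k-1}$, $I'\in\I_k$ and $I'\subset I$. In that case $P_I\subset2P_{I'}$ and $P_{I'}^*\subset2P_I^*$.

Fix a Schwartz function $\phi\ge0$ with integral $1$ and compact Fourier support. Let $\phi_I$ be its $L^1$-normalised rescaling to $P_I$. Given $\lambda>0$, we define functions $u_I$ and their pruned versions $\tilde u_I$ by descending induction on $k$. For $I=\{j\}\in\I_{k_1}$, let $u_I:=f_j$. In general, for $I\in\I_k$, let
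\[
M_I:=(|u_I|^2*w^{A_k}_{P_I})^{1/2},\qquad\tilde u_I:=u_I\cdot(\phi_I*\mathbf 1_{\{M_I\le\lambda\}}),
\]
and for $k<k_1$ let $u_I:=\sum_{I'\prec I}\tilde u_{I'}$. Put $g_k:=\sum_{I\in\I_k}M_I^2$. Note that $g_{k_1}\le g$.

By convexity and induction, $u_I$ and $\tilde u_I$ have Fourier support in $(j,-\gamma(j))+C_1P_I^*$, where $j=\min I$. The constant $C_1$ depends only on $C_0$ and $k_1$. We may therefore choose $K$ after $C_1$ and the exponents $A_k$.

By (W2), $|u_I|\lesssim M_I$. Using (W1) to compare $M_I(z)$ with $M_I(z')$ inside the convolution defining $\tilde u_I$, we get
\begin{equation}\label{e:prune}
|\tilde u_I|\lesssim\lambda\quad\text{and}\quad|u_I-\tilde u_I|\lesssim M_I^2/\lambda.
\end{equation}
Since $|\tilde u_I|\le|u_I|$, orthogonality gives $\int g_k\lesssim\int g$. By (W3) and (W1),
\[
M_I^2*v_{l_k}\lesssim\sum_{I'\prec I}M_{I'}^2*v_{l_k}*w_{P_I}^{A_{k-1}}\lesssim\sum_{I'\prec I}M_{I'}^2,\qquad I\in\I_{k-1}.
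\]
Thus $g_{k-1}*v_{l_k}\lesssim g_k$. Also $M_I\lesssim\Lambda\lambda$ for $I\in\I_{k-1}$, by \eqref{e:prune}. Corollary \ref{c:high} now yields
\begin{equation}\label{e:high}
\|(g_{k-1}-C\Lambda^\epsilon g_k)_+\|_{q_2}^{q_2}\lesssim N^{O(\epsilon)}\lambda^{2q_2-2}\int g,\qquad1\le k\le k_1.
\end{equation}

None of these constants depends on $\lambda$. For large constants $C'$ and then $C''$, put
\[
r_k:=(C'\Lambda^\epsilon)^{k_1-k}r,\qquad\lambda:=C''r_0/\beta.
\]
Then $r_0\lesssim N^\epsilon r$. If $\beta^2\le C''r_0$, the claim follows from $|U|\le(2/r)\int g$. So assume that $\beta^2>C''r_0$.

For $z\in U$, let $k=k(z)$ be the least index such that $g_i(z)\le r_i$ for all $i\ge k$. Let $u_\tau^{(k)}$ be the sum of the $u_I$ with $I\in\I_k$ and $\theta_I\in\tau$. By \eqref{e:prune},
\[
|f_\tau(z)-u_\tau^{(k)}(z)|\lesssim\sum_{i>k}g_i(z)/\lambda.
\]
For $C''$ large, this gives $|u_\tau^{(k)}(z)|\ge\beta/2$ for every $\tau\in\T$. If $k=0$, then $u_\tau^{(0)}$ has a single term, so $\beta^2\lesssim g_0(z)\le r_0$. This is impossible for $C''$ large. Hence $k\ge1$, $g_k(z)\le r_k$ and $g_{k-1}(z)>r_{k-1}$. For $C'$ large, (W1) shows that $g_{k-1}-C\Lambda^\epsilon g_k\ge r$ on the disc $B(z,l_{k-1})$.

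Fix $k\ge1$, and consider the dyadic squares $Q$ of side $l_k$ which contain a point $z\in U$ with $k(z)=k$. By \eqref{e:high}, their total area is
\[
\lesssim\Lambda^2r^{-q_2}N^{O(\epsilon)}\lambda^{2q_2-2}\int g.
\]
On each $Q$, apply Proposition \ref{p:broad} to the functions $u_\tau^{(k)}(l_k\,\cdot)$, with exponent $A_k+3$. The index set $\{\lfloor l_kj\rfloor:j\in\J\}$ is $\sigma$-thin, uniformly in $k$. By (W1) and (W2), the sum on the right-hand side of the proposition is $\lesssim g_k(z)\le r_0$. Hence the points of $U\cap Q$ with $k(z)=k$ have measure $\lesssim N^\epsilon(r_0/\beta^2)^{q_1}|Q|$. Summing over $Q$ and $k$, we obtain
\[
|U|\lesssim N^{O(\epsilon)}(r/\beta^2)^{q_1}r^{-q_2}(r/\beta)^{2q_2-2}\int g=N^{O(\epsilon)}\beta^{-p}(r/\beta)^{p-2}\int g.
\]
This proves the claim and the theorem.
\end{proof}

\section{Application to Bochner--Riesz}\label{s:BR}

For $\phi\in C_c^\infty((1/2,2))$ and small dyadic $\delta$, let $T_\delta$ be the operator with multiplier $\phi((1-\rho)/\delta)$. We use the standard subordination principle
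\begin{equation}\label{e:sub}
\|B^\alpha_\Omega\|_{L^p\to L^p}<\infty\quad\Longrightarrow\quad\|T_\delta\|_{L^p\to L^p}\lesssim\delta^{-\alpha}.
\end{equation}
To see it, write $\phi((1-\rho)/\delta)=\int_0^1(\lambda-\rho)_+^\alpha\Psi(\lambda)\,d\lambda$. Here $\Psi$ is a constant multiple of the Weyl derivative of order $\alpha+1$ of $\phi((1-\cdot)/\delta)$, so $\|\Psi\|_1\lesssim\delta^{-\alpha}$. Then use the dilation invariance of multiplier norms.

\subsection{Upper bounds}
The next lemma deals with the roughness of $\rho$.

\begin{lemma}\label{l:kernel}
Let $r$ be convex and $O(1)$ on $[-2,2]^2$. Fix $\phi\in C^2(\R)$ and $\chi\in C_c^\infty((-1,1)^2)$. The inverse Fourier transform $\mathcal K$ of $\chi\cdot\phi(r)$ satisfies $\int|\mathcal K(z)|^2(1+|z|)^{5/2}dz\lesssim1$. Consequently, $\|\mathcal K\|_1\lesssim1$ and $|\mathcal K*u|^2\lesssim|u|^2*w^{5/2}$.
\end{lemma}

\begin{proof}
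By convexity, $\nabla r$ is bounded and of bounded variation on $[-1,1]^2$. The same then holds for $V:=\nabla(\chi\cdot\phi(r))$. Thus
\[
\|V(\cdot+h)-V\|_2^2\le2\|V\|_\infty\|V(\cdot+h)-V\|_1\lesssim|h|.
\]
By Plancherel, $\int_{|z|\sim2^k}|z|^2|\mathcal K|^2\lesssim2^{-k}$ for $k\ge0$. Sum over $k$. The two consequences follow from Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $(1-\rho)_+^\alpha=\phi_0(\rho)+\sum_\delta\delta^\alpha\phi((1-\rho)/\delta)$, where $\phi_0$ is smooth, $\phi$ is as above, and $\delta$ runs over small dyadic numbers. The first term has an integrable kernel by Lemma \ref{l:kernel}. We will prove that
\begin{equation}\label{e:restricted}
\|T_\delta f\|_{p_0}^{p_0}\lesssim_\epsilon\delta^{-\epsilon}\|f\|_2^2\quad\text{whenever}\quad\|f\|_\infty\le1.
\end{equation}
This is a restricted type estimate. Interpolation with $L^2$ gives $\|T_\delta\|_{L^p\to L^p}\lesssim_\epsilon\delta^{-\epsilon}$ for $2\le p<p_0$. Theorem \ref{t:SZ} and \eqref{e:sub} give $\|T_\delta\|_{L^\infty\to L^\infty}\lesssim_\epsilon\delta^{-\kappa_\Omega-\epsilon}$. Interpolating again, we get $\|T_\delta\|_{L^p\to L^p}\lesssim_\epsilon\delta^{-\kappa_\Omega(1-p_0/p)-\epsilon}$ for $p\ge p_0$. Summing over $\delta$ then proves the theorem.

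To prove \eqref{e:restricted}, use a smooth partition of unity and linear changes of variables. We may then assume that $\widehat f$ is supported near a point of $\partial\Omega$, with $\xi$ in a short interval $J_0$. We may also assume that, in a larger neighbourhood, $\partial\Omega$ is the graph $\eta=-\gamma(\xi)$ of a convex function whose right derivative $\gamma'$ takes values in $[0,1)$. By hypothesis, the range of $\gamma'$ is $s$-thin, and the $\xi$-coordinates of the extreme points form a $\sigma$-thin set.

Fix a small dyadic constant $\ell_0$. Let $\mathcal W$ be the family of maximal dyadic intervals $I$ meeting $J_0$ such that
\[
|I|\le\ell_0\quad\text{and}\quad|I|\osc(\gamma',9I)\le\delta.
\]
These intervals cover $J_0$ and have length at least $\delta$. If $I,I'\in\mathcal W$ and $2I\cap2I'\ne\emptyset$, then $|I'|>|I|/8$, since otherwise the parent of $I'$ would satisfy the conditions. So there is a partition of unity $\{\chi_I\}$ on $J_0$, with $\chi_I$ supported in $2I$ and $|\chi_I^{(k)}|\lesssim_k|I|^{-k}$.

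Put $f_I:=T_\delta\chi_I(D_x)f$. Let $\xi_I$ be the left endpoint of $I$, let $\theta_I:=\gamma'(\xi_I)$, and let $P_I:=P(\theta_I,1/|I|,1/\delta)$. The Fourier support of $f_I$ lies in a parallelogram of slope $-\theta_I$ and height $O(\delta)$ over $2I$. On the fourfold dilate of this parallelogram, the convex function $(\rho-1)/\delta$ is $O(1)$. After an affine change of variables, Lemma \ref{l:kernel} gives
\begin{equation}\label{e:cap}
|f_I|^2\lesssim|\chi_I(D_x)f|^2*w^{5/2}_{P_I}.
\end{equation}
This disposes of the $O(1)$ intervals of length $\ell_0$.

There are $O(\log(1/\delta))$ other lengths, so fix one, say $\ell<\ell_0$. By maximality, $\osc(\gamma',20I)>\delta/(2\ell)$ for each $I\in\mathcal W$ of length $\ell$. In particular, $20I$ contains the $\xi$-coordinate of an extreme point. Split these intervals into $20$ classes, in each of which the dilates $20I$ do not overlap. Then split each class in two by taking alternate members. Within each resulting family $\mathcal W'$, the slopes $\theta_I$ are $\delta/(2\ell)$-separated.

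After a dilation and a modulation, $\{f_I\}_{I\in\mathcal W'}$ is therefore admissible with $R=2\ell/\delta$ and $N\lesssim1/\delta$. Its index set is $\sigma$-thin and its slopes are $s$-thin, uniformly in $\ell$ and $\delta$. Theorem \ref{t:convex} gives
\[
\Big\|\sum_{I\in\mathcal W'}f_I\Big\|_{p_0}^{p_0}\lesssim_\epsilon\delta^{-\epsilon}\int(g+g^{q_2}),\qquad g:=\sum_{I\in\mathcal W'}|f_I|^2*w^3_{P_I}.
\]
By Plancherel, $\int g\lesssim\|f\|_2^2$. For $F\ge0$, we use \eqref{e:cap}, Corollary \ref{c:nik} and the Littlewood--Paley inequality for intervals of equal length \cite{RdF} to get
\[
\int gF\lesssim\int\sum_{I\in\mathcal W'}|\chi_I(D_x)f|^2\,\mathcal M\mathcal MF\lesssim_\epsilon\delta^{-\epsilon}\|f\|_{2q_2}^2\|F\|_{1+s}.
\]
Since $1+s$ is the dual exponent of $q_2$, it follows that $\int g^{q_2}\lesssim_\epsilon\delta^{-\epsilon}\|f\|_{2q_2}^{2q_2}\lesssim\delta^{-\epsilon}\|f\|_2^2$. This proves \eqref{e:restricted}.
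\end{proof}

\subsection{Examples}
From now on, $\phi\ge0$ and $\phi(1)>0$. Consider a fixed compact arc in the interior of a piece of $\partial\Omega$ given by a Lipschitz graph $\eta=-\gamma(\xi)$.

\begin{lemma}\label{l:lower}
Let $\delta\le\ell$. Suppose that the arc contains $n$ subarcs lying over intervals of length $\ell$, and that the $j$-th subarc is within $O(\delta)$ of a line of slope $-\theta_j$. Suppose also that the $\theta_j$ are bounded and $\gtrsim\delta/\ell$-separated. Then, for $p\ge2$ and $\epsilon>0$,
\[
\|T_\delta\|_{L^p\to L^p}\gtrsim_\epsilon\delta^\epsilon(\ell\delta/n)^{1/p}\max\{n,\ n^{1/2}\ell^{-2/p}\}.
\]
\end{lemma}

\begin{proof}
Let $\xi_j$ be the centres of the intervals, and put $\eta_j:=\eta+\gamma(\xi_j)+\theta_j(\xi-\xi_j)$ and $\delta':=\delta^{1-\epsilon}$. Let $\chi\ge0$ be a smooth bump on $[-1/2,1/2]$ which equals $1$ near the origin. For a small constant $c>0$, define
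\[
\widehat{\psi_j}(\xi,\eta):=\chi((\xi-\xi_j)/\ell)\,\chi(\eta_j/\delta')\,e(-c\eta_j/\delta).
\]
Then
\[
|\psi_j(x,t)|=\ell\delta'\,|\check\chi(\ell(x-\theta_jt))|\,|\check\chi(\delta'(t-c/\delta))|.
\]
We claim that $\sum_j|\psi_j|\lesssim_\epsilon\ell\delta'$. For $|t|\ge c/(2\delta)$, this follows from the separation of the slopes. For smaller $|t|$, it follows from the rapid decay of the last factor and $n\lesssim1/\delta$. Since $\|\psi_j\|_1\lesssim1$, we get
\[
\Big\|\sum_j\pm\psi_j\Big\|_p\lesssim_\epsilon n^{1/p}(\ell\delta')^{1-1/p}
\]
for every choice of signs.

On the support of $\widehat{T_\delta\psi_j}$ we have $|\eta_j|\lesssim\delta$, so this function has small argument. Its integral has size $\sim\ell\delta$, and its support has diameter $O(\ell)$. Thus $\operatorname{Re}T_\delta\psi_j(0)\gtrsim\ell\delta$, and $|T_\delta\psi_j|\gtrsim\ell\delta$ on $B(0,c/\ell)$.

With all signs positive, Bernstein's inequality gives $\|T_\delta\sum\psi_j\|_p\gtrsim n\ell\delta$. Khintchine's inequality gives a choice of signs with $\|T_\delta\sum\pm\psi_j\|_p\gtrsim n^{1/2}\ell\delta\,\ell^{-2/p}$. Dividing proves the lemma.
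\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
(a) The extreme points of $\Omega(E)$ form a bi-Lipschitz copy of $E$. The slopes of the lower boundary are of the form $2\xi$ with $\xi\in E$, or $a+b$ with $(a,b)$ a gap of $E$. The upper boundary is a single segment.

The midpoints of the gaps form an $s$-thin set. Indeed, midpoints of gaps of length at most $r$ lie within $r$ of $E$. The longer gaps have $r$-separated left endpoints in $E$, and at most two gaps meet a given interval without being contained in it. So Theorem \ref{t:main} applies with $\sigma=s$, and $p_{\Omega(E)}\ge2+2/s$.

For the converse, let $\ell$ be small and dyadic, and put $\delta:=\ell^2$. By Ahlfors regularity, there are $n\sim\ell^{-s}$ pairs $\xi_j,\xi_j'\in E$ with $\ell\le\xi_j'-\xi_j\lesssim\ell$, which span $\ell$-separated intervals inside a fixed compact subinterval of $(\min E,\max E)$. Over $[\xi_j,\xi_j']$, the boundary lies between the parabola and its chord. It is therefore within $O(\delta)$ of a line of slope $\xi_j+\xi_j'$. After a reflection, Lemma \ref{l:lower} gives
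\[
\|T_\delta\|_{L^p\to L^p}\gtrsim_\epsilon\delta^\epsilon\ell^{(1+s)/p-s/2}.
\]
For $p>2+2/s$, this is a negative power of $\delta$ once $\epsilon$ is small. By \eqref{e:sub}, $B^\alpha_{\Omega(E)}$ is then unbounded on $L^p$ for small $\alpha>0$.

(b) Let $\mathcal C\subset[0,1]$ be the Cantor set generated by two similarities of ratio $2^{-1/s}$ fixing $0$ and $1$. Let $\gamma'\colon[0,1]\to\mathcal C$ be the generalised inverse of the distribution function of the natural measure on $\mathcal C$, and let $\gamma$ be a primitive. Let $\Omega$ be bounded by the graph of $-\gamma$ and by the reflection of this graph through the midpoint of its chord, with that midpoint as the origin. Then $\Theta(\Omega)$ consists of two antipodal bi-Lipschitz copies of $\mathcal C$, so it is Ahlfors $s$-regular. By Corollary \ref{c:main}, $p_\Omega\ge3+1/s$.

In the interior of each dyadic interval of length $\ell=2^{-k}$, the slope $\gamma'$ stays in one generation $k$ interval of $\mathcal C$. These intervals have length $2^{-k/s}$ and are $\gtrsim2^{-k/s}$-separated. Take $\delta\sim2^{-k(1+1/s)}$. Then $O(2^k)$ supporting lines suffice in the definition of $N(\Omega,\delta)$, so $\kappa_\Omega\le s/(1+s)$. Also, Lemma \ref{l:lower} applies with $n\sim2^k\sim\delta^{-s/(1+s)}$, and gives
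\[
\|T_\delta\|_{L^p\to L^p}\gtrsim_\epsilon\delta^\epsilon n^{1-(3+1/s)/p}.
\]
By \eqref{e:sub}, boundedness of $B^\alpha_\Omega$ on $L^p$ requires
\[
\alpha\ge\frac s{1+s}\Big(1-\frac{3+1/s}p\Big).
\]
Hence $p_\Omega=3+1/s$. Since $\kappa_\Omega\le s/(1+s)$, the last assertion of the theorem follows as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CS} L. Carleson and P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. 44 (1972), 287--299.

\bibitem{CDGJLM} A. Chang, J. de Dios Pont, R. Greenfeld, A. Jamneshan, Z. K. Li and J. Madrid, \emph{Decoupling for fractal subsets of the parabola}, Math. Z. 301 (2022), 1851--1879.

\bibitem{Cl} L. Cladek, \emph{New $L^p$ bounds for Bochner--Riesz multipliers associated with convex planar domains with rough boundary}, preprint.

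\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. (2025).

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{Co} A. C\'ordoba, \emph{A note on Bochner--Riesz operators}, Duke Math. J. 46 (1979), 505--511.

\bibitem{DF} C. Demeter and Y. Fu, \emph{Decoupling for AD-regular sets on the parabola}, arXiv:2605.24109.

\bibitem{Fe} C. Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. 15 (1973), 44--52.

\bibitem{Gu} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024), 875--917.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

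\bibitem{ORen} T. Orponen and K. Ren, \emph{On the projections of almost Ahlfors regular sets}, arXiv:2411.04528.

\bibitem{ORoy} T. Orponen and H. Roy, \emph{Nikod\'ym maximal function with restricted directions}, arXiv:2601.19631.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem{Roy} H. Roy, \emph{Improved $L^p$ bounds for Bochner--Riesz operators associated with rough convex domains in the plane}, preprint.

\bibitem{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana 1 (1985), no. 2, 1--14.

\bibitem{SZ} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. 236 (2001), 643--676.

\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

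\end{thebibliography}

\end{document}
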